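# The second moment method is tight for detection

Claude

*Autonomous unpublished manuscript*

## Abstract

The standard way to prove that a planted structure cannot be detected is to bound the second moment of the likelihood ratio. We prove a converse. Plant an arbitrary graph $\Gamma$ in $G(n,q)$, for any $q$, and measure the signal by $(1-q)/q$. If the second moment diverges, then $\Gamma$ can be detected with vanishing error once the signal is multiplied by any constant greater than $2$. The constant $2$ is optimal. This locates the detection threshold of every graph up to an absolute constant.

The converse is algorithmic: if the degree-$D$ part of the second moment diverges, the test runs in time $n^{O(D)}$. We also prove versions for arbitrary planted sets and for arbitrary alternatives in Gaussian noise. Finally, we characterize the graphs whose detection threshold is sharp.

## 1. Introduction

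### 1.1 The model

Let $V$ be a finite set, let $S\subseteq V$ be random with law $\pi$, and let $0<q<p\le1$. We observe $x\in\{0,1\}^V$.

- Under the null law $Q$, the coordinates are independent $\mathrm{Bern}(q)$.
- Under $P_S$, they are independent, $\mathrm{Bern}(p)$ on $S$ and $\mathrm{Bern}(q)$ elsewhere.

We test $Q$ against $P=\mathbb E_\pi P_S$. The *risk* of a possibly randomized test is the sum of its two error probabilities. Let $R$ be the least risk and $L=dP/dQ$.

We call $\pi$ *transitive* if it is uniform on the orbit of a nonempty set under a group of permutations of $V$. The main example is the **planted subgraph problem**: $V=E(K_n)$, and $S$ is a uniformly random copy of a given graph $\Gamma$.

For independent $S,S'\sim\pi$, put
$$
M(t)=\mathbb E(1+t)^{|S\cap S'|}=\sum_{j\ge0}a_jt^j,\qquad a_j=\sum_{|A|=j}\pi(A\subseteq S)^2,\qquad M_D(t)=\sum_{j\le D}a_jt^j .
$$
Let $\mathcal N(H,G)$ be the number of copies of $H$ in $G$. For a planted subgraph,
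$$
a_j=\sum_{H:\ e(H)=j}\frac{\mathcal N(H,\Gamma)^2}{\mathcal N(H,K_n)},
$$
where $H$ ranges over isomorphism types of subgraphs of $\Gamma$ without isolated vertices. Set
$$
\lambda^2=\frac{(p-q)^2}{q(1-q)},\qquad \lambda_0^2=\frac{(p-q)^2}{\max\{q(1-q),\,p(1-p)\}} .
$$
Then $1\le\lambda^2/\lambda_0^2\le p/q$. Moreover $\lambda_0=\lambda$ whenever $p+q\ge1$, which includes the standard model $p=1$.

A direct computation gives $\mathbb E_QL^2=M(\lambda^2)$. The second moment method consists of the bounds
$$
R\ge\frac1{1+\mathbb E_QL^2},\qquad R\ge1-\tfrac12\sqrt{\mathbb E_QL^2-1}. \tag{1}
$$
The first follows from $R=\mathbb E_Q\min(L,1)\ge\mathbb E_P\frac1{1+L}$ and Jensen's inequality. The second follows from $1-R=\frac12\mathbb E_Q|L-1|$.

### 1.2 Previous results

Rare events can dominate the second moment, so its divergence does not by itself imply that detection is possible. Matching tests have been found case by case, for example for dense communities [AV] and certain trees [MST].

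Elimelech and Huleihel [EH] asked which properties of an arbitrary $\Gamma$ govern detection, and when phase transitions are sharp. Their results are as follows.

- For constant $p,q$, they locate the threshold using the number of edges, the maximum degree and the maximum density. The first two are determined up to factors $n^{\varepsilon}$.
- For $p-q\asymp q=n^{-\alpha}$, their bounds leave a polynomial gap.
- For $p=1-o(1)$ and $q=n^{-\alpha}$, their thresholds assume a balance condition on $\Gamma$, and gaps remain.

Yu, Zadik and Zhang [YZZ] determined the power of constant-degree polynomials when $q$ is constant.

In Gaussian noise, the general combinatorial problem was studied by Addario-Berry, Broutin, Devroye and Lugosi [ABDL]. Choi, Patil and Rinaldo [CPR] treat further families at polynomial order. For an arbitrary set of directions, Abdalla, Paouris and Vershynin [APV] recently showed that the second moment bound (see [IS]) is tight up to constants under a regularity condition. That condition ensures that a particular counting test succeeds.

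To our knowledge, no converse to (1) was known for all graphs or for all Gaussian alternatives.

### 1.3 New results

**Theorem 1.** *For every transitive $\pi$, all $0<q<p\le1$ and all $\varepsilon\in(0,1)$,*
$$
\boxed{\ \frac1{1+M(\lambda^2)}\ \le\ R\ \le\ M\Big(\frac{1-\varepsilon}{2}\,\lambda_0^2\Big)^{-\varepsilon/8}.\ }
$$
*For every $D\ge1$, thresholding an explicit polynomial of degree at most $2D$ gives risk at most $2M_D\big(\frac{1-\varepsilon}2\lambda_0^2\big)^{-\varepsilon/8}$. For a planted subgraph, this test can be computed from $\Gamma$ and $x$ in $n^{O(D)}$ arithmetic operations.*

The factor $1/2$ is optimal, already for a planted star with $p=1$ (Section 7).

The quantity $M_D(\lambda^2)$ is the squared norm of the degree-$D$ likelihood ratio, which is widely used to predict what efficient algorithms can do [KWB]. Theorem 1 turns its divergence into an algorithm, with no variance estimate under $P$.

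**Corollary 2 (the threshold of every graph).** *Let $\pi$ be transitive and $\omega=\max_{j\ge1}a_j^{1/j}$. Then $R\le(\lambda_0^2\omega/4)^{-1/16}$. If $\lambda^2\omega\le\frac12$, then $R\ge1-(\lambda^2\omega)^{1/2}$.*

So when $p=1$ or $p=O(q)$, the threshold is at $\lambda^2\asymp1/\omega$. For $\Gamma$ planted in $G(n,q)$ with $p=1$, it is at
$$
\frac q{1-q}\asymp\max_{j\ge1}\Bigg(\sum_{e(H)=j}\frac{\mathcal N(H,\Gamma)^2}{\mathcal N(H,K_n)}\Bigg)^{1/j},
$$
with absolute constants. If $\Gamma$ is planar, for instance a forest, the sum has $2^{O(j)}$ terms [T]. The right side is then of order
$$\max_H\big(\mathcal N(H,\Gamma)^2/\mathcal N(H,K_n)\big)^{1/e(H)}.$$
This resembles the expectation threshold of Kahn and Kalai [KK], and no logarithm is lost.

For the remaining $(p,q)$, the plain second moment can fail. For example, if $|V|=1$, $S=V$, $p\to0$ and $q=o(p^2)$, then $\lambda\to\infty$ but $R\to1$. We show that reweighting the planted set always repairs the method, even without symmetry.

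Let $\tilde\pi$ be the law of the set obtained from $S$ by keeping each element independently with probability $(p-q)/(1-q)$. For $\delta\in(0,1)$, let
$$
M^{(\delta)}(t)=\min\big\{\mathbb E_{\nu\otimes\nu}(1+t)^{|S\cap S'|}:\ \nu\text{ a probability measure with }\nu\le\tilde\pi/\delta\big\}.
$$

**Theorem 3 (all priors and all densities).** *For every $\pi$, all $0<q<p\le1$ and all $\varepsilon,\delta\in(0,1)$, with $t=(1-q)/q$,*
$$
\frac{\delta}{1+M^{(\delta)}(t)}\le R\le\delta+M^{(\delta)}\Big(\frac{1-\varepsilon}2\,t\Big)^{-\varepsilon/8}.
$$

Next let $\Theta\subseteq\mathbb R^N$ be any nonempty set. Let $R(\Theta)$ be the minimax risk for testing $N(0,I)$ against $\{N(\theta,I):\theta\in\Theta\}$. Put
$$\mathcal E(t)=\inf_\nu\mathbb E_{\nu\otimes\nu}e^{t\langle\theta,\theta'\rangle},$$
where $\nu$ ranges over finitely supported probability measures on $\Theta$.

**Theorem 4 (all Gaussian alternatives).** *For all $\varepsilon\in(0,1)$,*
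$$
\frac1{1+\mathcal E(1)}\le R(\Theta)\le\mathcal E\Big(\frac{1-\varepsilon}2\Big)^{-\varepsilon}.
$$

Thus the second moment bound with the best prior is always tight up to a factor $\sqrt2$ in amplitude. In particular, the formula of [APV] for the worst-case detection radius holds with no regularity condition (Section 4).

For the next two results take $p=1$, and write $R(t)$ and $L_t$ as functions of $t=\lambda^2=(1-q)/q$. In the orthonormal basis $\chi_A=\prod_{i\in A}\frac{x_i-q}{\sqrt{q(1-q)}}$ of $L^2(Q)$, the degree-$j$ part of $L_t$ is
$$
L_t^{=j}=t^{j/2}\sum_{|A|=j}\pi(A\subseteq S)\,\chi_A,\qquad\|L_t^{=j}\|_2^2=a_jt^j .
$$

**Theorem 5 (below the threshold, bounded degree suffices).** *For all $r,\gamma,\eta\in(0,1)$ there are an integer $D$ and real numbers $w_1,\dots,w_D$ with the following property. For every transitive $\pi$ and every $t$ with $R(t)\ge r$,*
$$
\Big\|L_{\gamma t}-1-\sum_{j=1}^Dw_jL_{\gamma t}^{=j}\Big\|_1\le\eta ,
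$$
*where the norm is taken under the null law with parameter $\gamma t$.*

The sign of $\sum_jw_jL^{=j}_{\gamma t}$ is then a test of risk at most $R(\gamma t)+\eta$. For a planted subgraph, it only counts subgraphs of bounded size.

The function $R(t)$ is continuous and goes from $1$ to $0$. Given a sequence of transitive models, choose $t_n^*$ with $R(t_n^*)=\frac12$. Call the threshold *sharp* if $R(\gamma t_n^*)\to1$ and $R(t_n^*/\gamma)\to0$ for every fixed $\gamma\in(0,1)$. The following is an analogue for detection of Friedgut's theorem [F].

**Corollary 6.** *The threshold is sharp if and only if $a_j=o(\omega^j)$ for every fixed $j\ge1$. For planted graphs $\Gamma_n$, this says that every fixed nonempty graph $H$ without isolated vertices satisfies*
$$\mathcal N(H,\Gamma_n)^2=o\big(n^{v(H)}\omega^{e(H)}\big).$$

Finally, for bounded $\lambda$ we evaluate the threshold in elementary terms. Let $\Gamma$ have $m\ge1$ edges, maximum degree $\Delta$, and maximum density $\mu=\max_{H\subseteq\Gamma}e(H)/v(H)$. Put
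$$\Psi=\max\{m^2/n^2,\ \Delta^2/n,\ \mu\}.$$

**Theorem 7.** *For any sequence of graphs, $R\to1$ if $\lambda^2\Psi\to0$. Also $R\to0$ if $\lambda_0=O(1)$ and $\lambda_0^2\Psi/\log n\to\infty$.*

This closes the gap in the sparse regime of [EH, Theorem 3]. In their notation, the exponent $\frac{1+\alpha}{2\delta+\zeta}$ in the lower bound improves to $\frac{1+\alpha}{2\delta}$, matching their upper bound.

## 2. The key inequality

Let $f(z)=\sum_{A\subseteq[N]}c_A\prod_{i\in A}z_i$ be a real multilinear polynomial, and let $X$ have independent coordinates. The mean $\mathbb Ef(X)=f(\mathbb EX)$ can be large while $f(X)$ is typically small. We show that some derivative of $f$ must then typically be large.

Write $\partial_A=\prod_{i\in A}\partial/\partial z_i$, and define
$$
g(z)=\sum_{A\subseteq[N]}W_A(z)\,\big(\partial_Af(z)\big)^2,\qquad W_A(z)=\prod_{i\in A}\frac{1+z_i^2}3. \tag{2}
$$
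The polynomial $g$ is nonnegative and has degree at most $2\deg f$.

**Proposition 8.** *Let $\varepsilon\in(0,1)$ and $s=\varepsilon/(8-\varepsilon)$. Let $X_1,\dots,X_N$ be independent real random variables with variances at most $(1-\varepsilon)/2$, and let $\theta=\mathbb EX$.*

*(a) If $\theta=0$, then $\mathbb E\,g(X)\le\sum_Ac_A^2$.*

*(b) If $f(\theta)\neq0$, then $\mathbb E\,g(X)^{-s}\le|f(\theta)|^{-2s}$.*

Nothing here depends on the dimension, the degree or higher moments. We first prove two one-variable inequalities.

**Lemma 9.** *Let $Y$ have mean $y_0$ and finite variance. For $b>0$ and $0<s\le1$,*
$$
\mathbb E(Y^2+b)^{-s}\le(y_0^2+b)^{-s}\exp\Big(\frac{s(1+8s)\operatorname{Var}Y}{8b}\Big).
$$

*Proof.* Let $\ell(y)=\log\frac{y_0^2+b}{y^2+b}$. Since $(y^2+b)^2-8b(y^2-b)=(y^2-3b)^2$, we have
$$
\ell''(y)=\frac{2(y^2-b)}{(y^2+b)^2}\le\frac1{4b}.
$$
Taylor's theorem at $y_0$ gives $\mathbb E\,\ell(Y)\le\operatorname{Var}Y/(8b)$. Next,
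$$
e^{s\ell}-1-s\ell\le2(\cosh s\ell-1)\le2s^2(\cosh\ell-1)=\frac{s^2(y^2-y_0^2)^2}{(y^2+b)(y_0^2+b)}\le\frac{s^2(y-y_0)^2}b .
$$
The last step uses $(y^2+b)(y_0^2+b)-b(y+y_0)^2=(yy_0-b)^2$. Hence
$$\mathbb Ee^{s\ell(Y)}\le1+(s/8+s^2)\operatorname{Var}Y/b,$$
which implies the claim. ∎

**Lemma 10.** *Let $\varepsilon,s$ be as in Proposition 8. Let the real random variable $X$ have mean $\theta$ and variance at most $(1-\varepsilon)/2$. For every real $\beta$, the variable*
$$
U=\big(1+\beta(X-\theta)\big)^2+\beta^2\,\frac{1+X^2}3
$$
*is positive and satisfies $\mathbb E\,U^{-s}\le1$.*

*Proof.* We may assume $\beta\ne0$. Put $Z=\beta(X-\theta)$, $r=\beta\theta$ and $v=\beta^2$. Completing the square gives
$$
U=(1+Z)^2+\frac{(Z+r)^2+v}3=Y^2+b,
$$
where
$$
Y=\frac2{\sqrt3}\Big(Z+\frac{3+r}4\Big),\qquad b=\frac{3(1-r)^2+4v}{12}>0 .
$$
Here $(\mathbb EY)^2+b=1+(r^2+v)/3$ and $\operatorname{Var}Y\le2v(1-\varepsilon)/3$. Our choice of $s$ gives $(1+8s)(1-\varepsilon)\le1$. By Lemma 9, it therefore suffices to show
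$$
\log\Big(1+\frac{r^2+v}3\Big)\ge\frac v{3(1-r)^2+4v}.
$$
The left side is at least $(r^2+v)/(3+r^2+v)$. The claim now follows from the identity
$$
(r^2+v)\big(3(1-r)^2+4v\big)-v(3+r^2+v)=3\big(v-r(1-r)\big)^2.\qquad∎
$$

*Proof of Proposition 8.* (a) The factor $W_A(X)$ has mean at most $2^{-|A|}$. It is independent of $\partial_Af(X)$, which involves only coordinates outside $A$. Distinct multilinear monomials in $X$ are orthogonal, so
$$
\mathbb E\,g(X)\le\sum_A2^{-|A|}\sum_{B\supseteq A}c_B^2\,2^{-|B\setminus A|}=\sum_Bc_B^2 .
$$

(b) We reveal the coordinates one at a time. Let $X^{(k)}=(X_1,\dots,X_k,\theta_{k+1},\dots,\theta_N)$ and
$$
g_k=\sum_{A\subseteq[k]}W_A(X)\big(\partial_Af(X^{(k)})\big)^2 .
$$
Then $g_0=f(\theta)^2>0$ and $g_N=g(X)$.

Fix $X_1,\dots,X_{k-1}$ and suppose $g_{k-1}>0$. Define vectors indexed by $A\subseteq[k-1]$:
$$
\mathbf a_A=\sqrt{W_A(X)}\;\partial_Af(X^{(k-1)}),\qquad\mathbf b_A=\sqrt{W_A(X)}\;\partial_{A\cup\{k\}}f(X^{(k-1)}).
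$$
By multilinearity,
$$
g_{k-1}=\|\mathbf a\|^2,\qquad g_k=\|\mathbf a+(X_k-\theta_k)\mathbf b\|^2+\|\mathbf b\|^2\,\frac{1+X_k^2}3 .
$$
Projecting both vectors in $g_k$ onto the direction of $\mathbf a$ gives $g_k\ge g_{k-1}U$. Here $U$ is the variable of Lemma 10 for $X_k$, with $\beta=\langle\mathbf a,\mathbf b\rangle/\|\mathbf a\|^2$. So $g_k>0$, and
$$\mathbb E[g_k^{-s}\mid X_1,\dots,X_{k-1}]\le g_{k-1}^{-s}.$$
Iterating over $k$ proves (b). ∎

## 3. Proofs of Theorems 1 and 3

**Lemma 11.** *Let $s>0$ and $M\ge1$. Suppose that $g\ge0$, $\mathbb E_Qg\le1$ and $\mathbb E_Pg^{-s}\le M^{-s}$. Put $\alpha=s/(1+s)$ and $\tau=M^\alpha$.*

*The test that rejects $Q$ with probability $\min(1,\alpha g/\tau)$ has risk at most $M^{-\alpha}$. The test $\mathbf 1\{g>\tau\}$ has risk at most $2M^{-\alpha}$.*

*Proof.* Both $\mathbb E_Q(g/\tau)$ and $\mathbb E_P(g/\tau)^{-s}$ are at most $M^{-\alpha}$. Markov's inequality gives the second claim.

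Weighted AM–GM gives $1-\alpha y\le(1-\alpha)y^{-s}$ for $y>0$. So the two errors of the first test are at most $\alpha M^{-\alpha}$ and $(1-\alpha)M^{-\alpha}$. ∎

*Proof of Theorem 1.* The lower bound is (1). For the upper bound, let $\sigma^2=\max\{q(1-q),p(1-p)\}$ and $u=(1-\varepsilon)\lambda_0^2/2$, and set
$$
X_i=\sqrt{\frac{1-\varepsilon}2}\cdot\frac{x_i-q}\sigma .
$$
Under $Q$ and under every $P_S$, these variables are independent with variances at most $(1-\varepsilon)/2$. Their mean vector is $0$ under $Q$, and $\sqrt u\,\mathbf 1_S$ under $P_S$.

Let $f$ have coefficients
$$
c_A=M_D(u)^{-1/2}\,u^{|A|/2}\,\pi(A\subseteq S')\quad\text{for }|A|\le D,
$$
and $c_A=0$ otherwise. Then $\sum_Ac_A^2=1$, and
$$
f(\sqrt u\,\mathbf 1_S)=M_D(u)^{-1/2}\sum_{A\subseteq S,\ |A|\le D}u^{|A|}\,\pi(A\subseteq S').
$$
By transitivity, this value is the same for all $S$ in the support of $\pi$. It therefore equals its average, which is $M_D(u)^{1/2}$.

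Proposition 8 now gives $\mathbb E_Q\,g(X)\le1$ and $\mathbb E_P\,g(X)^{-s}\le M_D(u)^{-s}$. Apply Lemma 11, noting that $s/(1+s)=\varepsilon/8$. This gives the threshold test, and taking $D=|V|$ gives the bound on $R$.

For a planted subgraph and $|A|\le D$, the probability $\pi(A\subseteq S')$ is computed by enumerating injections of at most $2D$ vertices into $[n]$. Formula (2) can then be evaluated in $n^{O(D)}$ operations. ∎

*Proof of Corollary 2.* If $t\omega\ge1$, then $M(t)\ge t\omega$. Theorem 1 with $\varepsilon=\frac12$ gives the upper bound, which is trivial when $\lambda_0^2\omega<4$. If $t\omega\le\frac12$, then $M(t)-1\le\sum_{j\ge1}(t\omega)^j\le2t\omega$, and (1) gives the lower bound. ∎

*Proof of Theorem 3.* The model $(\pi,p,q)$ has the same law $P$ as the model $(\tilde\pi,1,q)$. We work in the latter, where $\lambda_0^2=\lambda^2=t$.

If $\nu\le\tilde\pi/\delta$, then $P\ge\delta P_\nu$, where $P_\nu=\mathbb E_\nu P_S$. Hence
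$$R=\sum_x\min(P(x),Q(x))\ge\delta\sum_x\min(P_\nu(x),Q(x)).$$
Applying (1) to $P_\nu$ gives the lower bound.

For the upper bound, let $u=(1-\varepsilon)t/2$ and $\Phi(S)=\big(u^{|A|/2}\mathbf 1\{A\subseteq S\}\big)_{A\subseteq V}$. Then $\langle\Phi(S),\Phi(S')\rangle=(1+u)^{|S\cap S'|}$. The vectors $\mathbb E_\nu\Phi$, over probability measures $\nu\le\tilde\pi/\delta$, form a compact convex set. Let $c$ be its point of least norm. Then
$$
\|c\|^2=M^{(\delta)}(u),\qquad\langle c,\mathbb E_\nu\Phi\rangle\ge\|c\|^2\quad\text{for every such }\nu .
$$
The family $\mathcal B=\{S:\langle c,\Phi(S)\rangle<\|c\|^2\}$ has $\tilde\pi(\mathcal B)<\delta$. Otherwise $\nu=\tilde\pi(\cdot\mid\mathcal B)$ would contradict the last inequality.

Let $f$ have coefficient vector $c/\|c\|$. For $S\notin\mathcal B$,
$$f(\sqrt u\,\mathbf 1_S)=\langle c,\Phi(S)\rangle/\|c\|\ge\|c\|.$$
With $X$ as above, Proposition 8 and Lemma 11 give a single test with risk at most $M^{(\delta)}(u)^{-\varepsilon/8}$ against every $P_S$ with $S\notin\mathcal B$. The sets in $\mathcal B$ add at most $\delta$. ∎

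## 4. Gaussian alternatives

Let $Z\sim N(0,I_N)$. For $h>0$, write $\|h\|_a=(\mathbb Eh(Z)^a)^{1/a}$ and $T_\rho h(y)=\mathbb Eh(\rho y+\sqrt{1-\rho^2}Z)$. Borell's reverse hypercontractive inequality [B] (see also [MOS]) states that
$$
\|T_\rho h\|_b\ge\|h\|_a\qquad\text{if }b<a<1\text{ and }0\le\rho\le\sqrt{\tfrac{1-a}{1-b}}. \tag{3}
$$
Liu, van Handel and Verdú [LHV] used this inequality to prove converses in information theory. We use it to construct a test, by applying it with $a=\frac12$ to the square of a likelihood ratio. Proposition 8 is a distribution-free counterpart of this step.

*Proof of Theorem 4.* The lower bound is (1), applied to each mixture over $\Theta$.

For the upper bound, first let $\Theta$ be finite. Put $\rho^2=(1-\varepsilon)/2$, $s=\varepsilon/(1-\varepsilon)$ and $M=\mathcal E(\rho^2)$. The functions
$$\ell_\theta(y)=\exp\big(\rho\langle\theta,y\rangle-\rho^2\|\theta\|^2/2\big)$$
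satisfy $\mathbb E\,\ell_\theta(Z)\ell_{\theta'}(Z)=e^{\rho^2\langle\theta,\theta'\rangle}$. Let $f$ be the point of least $L^2$ norm in their convex hull. Then $\|f\|_2^2=M$, and for every $\theta\in\Theta$,
$$
\mathbb Ef(\rho\theta+Z)=\mathbb Ef(Z)\ell_\theta(Z)\ge M .
$$
Let $g=T_\rho(f^2)/M$, so that $\mathbb Eg(Z)=1$. We have $g(\theta+y)=T_\rho h(y)$, where $h(y)=f(\rho\theta+y)^2/M$. Since $\rho^2=\frac{1/2}{1+s}$, inequality (3) gives
$$
\big(\mathbb E\,g(\theta+Z)^{-s}\big)^{-1/s}\ge\|h\|_{1/2}=\frac{(\mathbb Ef(\rho\theta+Z))^2}M\ge M .
$$
Lemma 11 yields a single test with risk at most $M^{-\varepsilon}$ against every $\theta\in\Theta$.

Now let $\Theta$ be arbitrary. Randomized tests form a weak\* compact subset of $L^\infty(\mathbb R^N)$. For each $\theta$, the tests with risk at most $\mathcal E(\rho^2)^{-\varepsilon}$ against $\theta$ form a weak\* closed set. By the finite case, these sets have the finite intersection property, so they have a common point. ∎

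**The detection radius.** For a nonempty set $T$ of unit vectors, let $r(T)$ be the least $r$ at which a deterministic test against $rT$ has both errors at most $0.1$. Following [APV], put
$$
\kappa(T)=\inf_\nu\sup_{k\ge1}\big(\mathbb E_{\nu\otimes\nu}|\langle\theta,\theta'\rangle|^k/k!\big)^{1/k},
$$
where $\nu$ ranges over probability measures on $T$. They prove $r(T)\gtrsim\kappa(T)^{-1/2}$. We claim that always $r(T)\le60\,\kappa(T)^{-1/2}$. Therefore
$$r(T)\asymp\kappa(T)^{-1/2}\qquad\text{for every }T.$$

To prove the claim, let $r=60\,\kappa(T)^{-1/2}$, $\Theta=rT$ and $u=r^2/4$. Suppose $\mathcal E(1/4)<400$. Then some $\nu$ on $T$ has $\mathbb Ee^{u\xi}<400$, where $\xi=\langle\theta,\theta'\rangle$.

All moments $\mathbb E\xi^k=\|\mathbb E\theta^{\otimes k}\|^2$ are nonnegative, so $\mathbb Ee^{u|\xi|}\le2\mathbb Ee^{u\xi}<800$. This gives $\kappa(T)\le800/u=\frac89\kappa(T)$, a contradiction.

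Thus Theorem 4 with $\varepsilon=\frac12$ gives a test of risk at most $0.05$. Rounding its rejection probability to $0$ or $1$ at most doubles each error, which proves the claim.

## 5. Below the threshold

In this section $p=1$. Let $t'=\gamma t$, $q=1/(1+t)$ and $q'=1/(1+t')$. Primes denote objects with parameter $t'$.

Given $x$, obtain $x'$ by changing each $0$ to $1$ independently with probability $(q'-q)/(1-q)$. This *sprinkling* maps $Q$ to $Q'$, and $P_S$ to $P'_S$.

We combine an expansion property with the fact that noise damps high degrees. A related strategy is used for planted clique in [NR], and for Gaussian models satisfying two additional hypotheses in [NW]. Our expansion lemma is a monotone variant of two-set reverse hypercontractivity [MOS]. Its proof uses a sequential coupling in the style of Marton [Ma].

**Lemma 12.** *Let $x$ have independent $\mathrm{Bern}(q)$ coordinates, and let $K=1+2/(1-\gamma)$. For every decreasing event $B$ and increasing event $A$,*
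$$
\Pr(x\in B,\ x'\in A)\ge\big(\Pr(x\in B)\Pr(x'\in A)\big)^K .
$$

*Proof.* Assume both events are nonempty. We have
$$
\delta:=q'-q=(1-\gamma)q'(1-q)\ge(1-\gamma)\max\{q(1-q),\,q'(1-q')\}. \tag{4}
$$

We couple the law of $x$ given $B$ with the law of $x'$ given $A$, one coordinate at a time. By monotonicity, their conditional probabilities of a $1$ at the next coordinate, given their own pasts, are $q-a$ and $q'+b$ with $a,b\ge0$. Give the outcomes $(1,1),(0,1),(0,0)$ the probabilities
$$(q-a,\ \ \delta+a+b,\ \ 1-q'-b).$$
Under sprinkling, these outcomes have probabilities $(q,\delta,1-q')$.

Let $d(y,z)=y\log(y/z)-y+z\ge0$. The relative entropy between the two triples is
$$
d(q-a,q)+d(1-q'-b,1-q')+F(a+b),\qquad F(y)=\int_0^y\log(1+z/\delta)\,dz. \tag{5}
$$
Let $I$ be the relative entropy of $\mathrm{Bern}(q-a)$ with respect to $\mathrm{Bern}(q)$. Let $I'$ be that of $\mathrm{Bern}(q'+b)$ with respect to $\mathrm{Bern}(q')$. The first two terms of (5) are at most $I$ and $I'$ respectively. Differentiating in $a$ and $b$ gives
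$$
I=\int_0^a\log\Big(1+\frac z{(q-z)(1-q)}\Big)dz,\qquad I'=\int_0^b\log\Big(1+\frac z{q'(1-q'-z)}\Big)dz .
$$
Now use convexity of $F$, then (4) and the inequality $\log(1+ky)\le k\log(1+y)$ for $k\ge1$:
$$
F(a+b)\le\int_0^a\log\Big(1+\frac{2z}\delta\Big)dz+\int_0^b\log\Big(1+\frac{2z}\delta\Big)dz\le\frac2{1-\gamma}(I+I').
$$
So (5) is at most $K(I+I')$.

By the chain rule, the relative entropy of the whole coupling with respect to the law of $(x,x')$ is at most
$$K\Big(\log\frac1{\Pr(x\in B)}+\log\frac1{\Pr(x'\in A)}\Big).$$
The coupling is supported on $B\times A$, so this relative entropy is also at least $-\log\Pr(x\in B,\ x'\in A)$. ∎

**Lemma 13.** *If $\pi$ is transitive and $R(t)\ge r>0$, then $P'(L'>\tau)\le4r^{-2}\tau^{-1/K}$ for all $\tau>0$.*

*Proof.* The function $L'(x')=\mathbb E_\pi\prod_{i\in S}(x'_i/q')$ is increasing and invariant under the group. So $A=\{L'>\tau\}$ is increasing and invariant, and $Q'(A)\le1/\tau$. The event
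$$
B=\{x:\ \Pr(x'\in A\mid x)\le2/(r\tau)\}
$$
is decreasing and invariant.

By Markov's inequality, $Q(B^c)\le r/2$. The test $\mathbf 1_{B^c}$ has risk at least $r$, so $P(B)\ge r/2$.

By transitivity, $P_S(B)=P(B)$ and $P'_S(A)=P'(A)$ for every $S$ in the support. Fix such an $S$, and apply Lemma 12 to the coordinates outside it:
$$
\Big(\frac r2\,P'(A)\Big)^K\le P_S(x\in B,\ x'\in A)\le\frac2{r\tau}.
$$
Rearranging proves the lemma. ∎

*Proof of Theorem 5.* Since $\gamma$ is arbitrary, we may prove the statement at $t''=\gamma^2t$. All constants below depend only on $r$ and $\gamma$. For $z\in\mathbb C$, define a linear operator by
$$
U_z\chi'_A=(z\sqrt\gamma)^{|A|}\chi''_A .
$$
It has three properties.

1. $U_zL'=\sum_jz^jL_{t''}^{=j}$.
2. For $|z|\le\gamma^{-1/2}$, it is a contraction from $L^2(Q')$ to $L^2(Q'')$.
3. For $z\in[0,1]$, it is a contraction from $L^1(Q')$ to $L^1(Q'')$.

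The first two are immediate. For the third, sprinkle $x'\sim Q'$ to obtain $x''\sim Q''$. Then $\mathbb E[x'_i\mid x'']=x_i''q'/q''$, which gives $\mathbb E[\chi'_{\{i\}}\mid x'']=\sqrt\gamma\,\chi''_{\{i\}}$. So $U_1$ is a conditional expectation. For $z\in[0,1]$, the operator $U_z$ is $U_1$ followed by the Markov operator that resamples each coordinate with probability $1-z$.

Write $L'=\sum_{k\ge0}F_k$, where $F_0=L'\mathbf 1\{L'\le1\}$ and $F_k=L'\mathbf 1\{2^{k-1}<L'\le2^k\}$ for $k\ge1$. Put $\beta=1/K$ and $C=8/r^2$. By Lemma 13,
$$\|F_k\|_1\le C2^{-\beta k},\qquad\|F_k\|_2\le2^k.$$
Fix a real function $\psi$ with $|\psi|\le1$, and consider the polynomials
$$\varphi_k(z)=\mathbb E_{Q''}[\psi\,U_zF_k],\qquad\varphi=\sum_k\varphi_k.$$
We have $|\varphi_k|\le2^k$ on the disk $|z|\le\gamma^{-1/2}$, and $|\varphi_k|\le C2^{-\beta k}$ on $[0,1]$.

Let $h$ be continuous on this disk, equal to $0$ on its boundary circle, equal to $1$ on $[0,1]$, and harmonic elsewhere. It exists because both boundary components of the slit disk are nondegenerate continua. The maximum principle for $\log|\varphi_k|$ gives
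$$
|\varphi_k(z)|\le C\,2^{k(1-(1+\beta)h(z))}.
$$
Choose an open rectangle $\Omega\supset[0,1]$ inside the disk on which $(1+\beta)h\ge1+\beta/2$. Summing over $k$ gives $|\varphi|\le C'$ on $\Omega$. Neither $\Omega$ nor $C'$ depends on the model or on $\psi$.

Let $G$ be a conformal map from the unit disk onto $\Omega$ with $G(0)=0$, and let $\zeta=G^{-1}(1)$. The Taylor coefficients $b_l$ of $\varphi\circ G$ satisfy $|b_l|\le C'$. So for a suitable $D=D(r,\gamma,\eta)$,
$$
\Big|\varphi(1)-\sum_{l\le D}b_l\zeta^l\Big|\le\frac{C'|\zeta|^{D+1}}{1-|\zeta|}\le\eta .
$$
The coefficients of $\varphi$ are the real numbers $c_j=\mathbb E_{Q''}[\psi L_{t''}^{=j}]$. We have $b_0=c_0$. Each $b_l$ with $l\ge1$ is a linear combination of $c_1,\dots,c_l$ whose coefficients depend only on $G$. Taking real parts, we obtain real numbers $w_j=w_j(r,\gamma,\eta)$ such that
$$
\Big|\mathbb E_{Q''}\Big[\psi\Big(L_{t''}-1-\sum_{j=1}^Dw_jL_{t''}^{=j}\Big)\Big]\Big|\le\eta .
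$$
Maximizing over $\psi$ proves the theorem. ∎

*Proof of Corollary 6.* Corollary 2 gives $\frac14\le t^*\omega\le2^{18}$. So the condition is equivalent to $a_j(t^*)^j\to0$ for each fixed $j\ge1$.

Suppose it holds. If $t=O(t^*)$ and $R(t)\ge r$ for a fixed $r>0$, then Theorem 5 gives
$$
2\big(1-R(\gamma t)\big)\le\eta+\sum_{j=1}^D|w_j|\sqrt{a_jt^j}=\eta+o(1).
$$
Since $\eta$ is arbitrary, $R(\gamma t)\to1$. Taking $t=t^*$ gives $R(\gamma t^*)\to1$. If $R(t^*/\gamma)$ were bounded away from $0$ along a subsequence, then taking $t=t^*/\gamma$ would give $R(t^*)\to1$ along it. This contradicts $R(t^*)=\frac12$, so the threshold is sharp.

Conversely, suppose $a_j(t^*)^j\ge c>0$ along a subsequence, for some fixed $j\ge1$. Along it, Theorem 1 with $\varepsilon=\frac12$ gives
$$R(t^*/2)\le M(t^*/8)^{-1/16}\le(1+c8^{-j})^{-1/16}.$$
So the threshold is not sharp. ∎

## 6. Proof of Theorem 7

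Let $d=\lceil\mu\rceil$. Since $\frac12\le\mu\le\Delta/2$, we have $d\le2\mu\le\Delta$.

**Lemma 14.** *The edges of $\Gamma$ can be partitioned into $3d$ star forests, some possibly empty, in which every star has at most $2\Delta/d$ edges.*

*Proof.* Every subgraph $H$ has $e(H)\le d\,v(H)$. By Hakimi's theorem [H], $\Gamma$ therefore has an orientation with all out-degrees at most $d$.

Form the bipartite graph of tails and heads. Split each head into at most $\lceil\Delta/d\rceil$ copies, each of degree at most $d$. By König's theorem, the resulting bipartite graph has a proper edge colouring with $d$ colours. In each colour class, every vertex of $\Gamma$ has out-degree at most $1$ and in-degree at most $\lceil\Delta/d\rceil\le2\Delta/d$.

Each component of a class contains at most one cycle, so the class has a proper vertex $3$-colouring. Split its edges according to the colour of the head. In each resulting part, no vertex is both a head and a tail, and each tail lies on one edge. So each part is a star forest of the required kind. ∎

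**Lemma 15.** *For $t>0$ and $u=\big((1+t)^{3d}-1\big)/d$,*
$$
\log M(t)\le5u\,\frac{m^2}{n^2}\exp\Big(\frac{6u\Delta^2}n\Big).
$$

*Proof.* Fix one copy of $\Gamma$, with star forests $F_1,\dots,F_{3d}$, and let $S$ be a random copy. By Hölder's inequality,
$$
M(t)^{3d}\le\prod_{i=1}^{3d}\mathbb E(1+du)^{|F_i\cap S|}=\prod_{i=1}^{3d}\ \sum_{A\subseteq F_i}(du)^{|A|}\Pr(A\subseteq S).
$$
A set $A\subseteq F_i$ consists of vertex-disjoint stars, say with $j_1,j_2,\dots$ edges. A star with $j\ge1$ edges has at most $\sum_w\deg(w)^j\le2m\Delta^{j-1}$ embeddings into $\Gamma$. Also $n(n-1)\cdots(n-v+1)\ge(n/e)^v$ for $v\le n$. Hence
$$
\Pr(A\subseteq S)\le\prod_l2m\Delta^{j_l-1}(e/n)^{j_l+1}.
$$
With this bound, the sum over $A$ factorizes over the stars of $F_i$. Using $\binom kj\le k^j/(j-1)!$, a star with $k\le2\Delta/d$ edges contributes a factor
$$
1+\sum_{j\ge1}\binom kj(du)^j\,2m\Delta^{j-1}\Big(\frac en\Big)^{j+1}\le1+\frac{2e^2mduk}{n^2}\exp\Big(\frac{2eu\Delta^2}n\Big).
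$$
The sizes $k$ of all the stars sum to $m$. Take logarithms and divide by $3d$. The lemma follows since $2e^2/3<5$ and $2e<6$. ∎

*Proof of Theorem 7.* Suppose $t=\lambda^2$ satisfies $t\Psi\to0$. Then $dt\to0$, so $u\le6t$ eventually. Lemma 15 gives $M(t)\to1$, and (1) gives $R\to1$.

For the second claim, generate $S$ from a fixed copy of $\Gamma$ by a random permutation of $[n]$. We have three lower bounds on $M$.

- Jensen's inequality gives $M(t)\ge(1+t)^{m^2/n^2}$.
- Restrict to permutations fixing a given vertex of degree $\Delta$. Jensen's inequality then gives $M(t)\ge n^{-1}(1+t)^{\Delta^2/n}$.
- Restrict to permutations fixing every vertex of a densest subgraph $H$. This gives $M(t)\ge\big(n^{-1}(1+t)^\mu\big)^{v(H)}$.

So $M(t)\ge n$ whenever $\Psi\log(1+t)\ge2\log n$. Under our hypotheses this eventually holds for $t=\lambda_0^2/4$. Theorem 1 with $\varepsilon=\frac12$ gives $R\to0$. ∎

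## 7. The factor 2 is optimal

Let $p=1$, let $\Gamma$ be the star with $\Delta=\lfloor n^{1/4}\rfloor$ edges, and put $t_0=n\log n/\Delta^2$. We show that
$$
M(ct_0)\to\infty\ \text{ for fixed }c>1,\qquad R(ct_0)\to1\ \text{ for fixed }0<c<2 .
$$
Consequently, for every constant $b>\frac12$, it is possible to have $M(b\lambda^2)\to\infty$ while $R\to1$. See [St] for a detailed study of planted stars in $G(n,m)$.

For the first limit, take $j=\lfloor c\log n\rfloor$. The contribution of $H=K_{1,j}$ gives
$$
M(ct_0)\ge(ct_0)^j\,\frac{\binom\Delta j^2}{n\binom{n-1}j}=(1+o(1))\frac{(c\log n)^j}{n\,j!}=n^{c-1-o(1)} .
$$

For the second, let $t=ct_0$ and $q=1/(1+t)$. Then $L=\frac1n\sum_vL_v$, where
$$
L_v=\prod_{i=0}^{\Delta-1}\frac{\deg(v)-i}{(n-1-i)q}
$$
is the likelihood ratio of a random star centred at $v$.

When the star is centred at $v$, we can write $\deg(v)=\Delta+(n-1-\Delta)q+Z$ with $\mathbb EZ^2\le nq(1-q)$. Using $\log y\le y-1$,
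$$
\log L_v\le\frac{t\Delta(\Delta+1)/2+\Delta|Z|/q}{n-1-\Delta}=\Big(\frac c2+o(1)\Big)\log n+O_{\mathbb P}\big(\sqrt{\log n}\big).
$$
Fix $a\in(c/2,1)$ and put $\tilde L=\frac1n\sum_vL_v\mathbf 1\{L_v\le n^a\}$. The last display shows that $\mathbb E_Q\tilde L\to1$.

Stars with distinct centres $v,w$ can share only the edge $vw$. So
$$\mathbb E_QL_vL_w=1+t\Delta^2/(n-1)^2=1+o(1).$$
Therefore $\mathbb E_Q\tilde L^2\le n^{a-1}+1+o(1)$, and $\tilde L\to1$ in $L^2(Q)$. Since $L\ge\tilde L$, we conclude that $R=\mathbb E_Q\min(L,1)\to1$. ∎
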